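\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The ellipticity ratio as a H\"older exponent]{The ellipticity ratio as a gradient H\"older exponent for quasilinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal exponent $\alpha_m$ in the $C^{1,\alpha}$ estimate for equations $\dv a(\nabla u)=0$ of $p$-Laplace type with structure constants $\lambda<\Lambda$. In every dimension, $\alpha_m>\lambda/\Lambda$ when $\Lambda/\lambda$ is close to one. For every non-minimal ratio, $\alpha_m\le\lambda/\Lambda+o(1)$ as $n\to\infty$, and $\alpha_m\le C\lambda/\Lambda$ for all $n\ge4$. Consequently, the $C^{p'}$ theorem for the $p$-Laplacian fails in high dimensions after any enlargement of the structure constants, and the planar bound $\sqrt{\lambda/\Lambda}$ in Hilbert's nineteenth problem fails from dimension four on.
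\end{abstract}

\maketitle

\section{Introduction}

This article concerns the best H\"older exponent for the gradient of solutions to
\begin{equation}\label{eq}
-\dv a(\nabla u)=0\quad\text{in }B_1\subset\R^n,\qquad n\ge2.
\end{equation}
The field $a:\R^n\to\R^n$ is continuous, vanishes at the origin, is $C^1$ elsewhere, and satisfies
\begin{equation}\label{struct}
|Da(\xi)|\le\Lambda|\xi|^{p-2},\qquad
\langle Da(\xi)z,z\rangle\ge\lambda|\xi|^{p-2}|z|^2
\end{equation}
for some $1<p<\infty$. Matrices carry the operator norm. We put $K=\Lambda/\lambda$, normalize $\lambda=1$, and call this class $\mathcal A(n,p,K)$. It is nonempty exactly when
\[
K\ge K_p:=\max\{p-1,(p-1)^{-1}\},
\]
the ratio of the $p$-Laplacian (Lemma \ref{const}). Let $\alpha_m(n,p,K)$ be the supremum of all $\alpha\in(0,1]$ for which
\begin{equation}\label{est}
[\nabla u]_{C^{0,\alpha}(B_{1/2})}\le C\|\nabla u\|_{L^\infty(B_1)}
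\end{equation}
holds, with one constant $C$, for all $a\in\mathcal A(n,p,K)$ and all Lipschitz solutions of \eqref{eq}.

The positivity of $\alpha_m$ follows from the De Giorgi--Nash theorem when $p=2$, and from the work of Uraltseva \cite{U}, DiBenedetto \cite{DB} and Tolksdorf \cite{To} in general. Its size limits the perturbation theory of \eqref{eq}. For example, for equations with H\"older coefficients and sources in $L^q$, the exponent of Ara\'ujo and Zhang \cite{AZ} is the smaller of an explicit number and an arbitrary number below $\alpha_m$.

In the plane the gradient is $K$-quasiregular, so $\alpha_m\ge1/K$ by Morrey's theorem \cite{Mo}; see \cite{BK,HZ,IM} for refinements. If $p=2$ and $a=\nabla F$, which is the setting of Hilbert's nineteenth problem, the planar estimate of Piccinini and Spagnolo \cite{PS} gives the exponent $K^{-1/2}$. For $n\ge3$ the linear theory only gives $\exp(-C\sqrt K)$ \cite{BG}, and Guerra \cite{G} has shown that this is optimal for linear equations with measurable coefficients. That does not decide the question for \eqref{eq}, whose linearized coefficients are functions of $\nabla u$.

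For the $p$-Laplacian with $p>2$ we have $1/K=1/(p-1)$. This is the exponent in the $C^{p'}$ conjecture, which asserts that $u\in C^{1,1/(p-1)}_{loc}$ whenever $\Delta_pu$ is bounded. The conjecture was proved in the plane by Ara\'ujo, Teixeira and Urbano \cite{ATU}, for $p$ near $2$ by Lee and Lee \cite{LL}, and for all $n$ and $p>2$ in a computer-assisted preprint of Lee and Oh \cite{LO}; see also \cite{BDN,Sh}. In each case the main step is to show that $p$-harmonic functions satisfy \eqref{est} with some $\alpha>1/K$.

Our main result shows that $1/K$ is a threshold for the whole class \eqref{struct}.

\begin{thm}\label{thm1}
Let $1<p<\infty$ and $K\ge K_p$.
\begin{enumerate}
\item[(a)] For each $n\ge2$ there is $\varepsilon_n>0$ such that
\[
\alpha_m(n,p,K)>\frac1K\qquad\text{if }1<K\le1+\varepsilon_n.
\]
\item[(b)] For every $K>K_p$,
\[
\limsup_{n\to\infty}\alpha_m(n,p,K)\le\frac1K.
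\]
\item[(c)] The bound in {\rm(a)} is the best dimension-free one to first order:
\[
\lim_{n\to\infty}\liminf_{K\downarrow1}\frac{1-\alpha_m(n,2,K)}{K-1}
=\lim_{n\to\infty}\limsup_{K\downarrow1}\frac{1-\alpha_m(n,2,K)}{K-1}=1.
\]
\end{enumerate}
\end{thm}

Part (a) requires no symmetry, homogeneity or variational structure. For the $p$-Laplacian it recovers the exponent gap of \cite{LL}. For large ratios, the rate $1/K$ already appears in dimension four.

\begin{thm}\label{thm2}
There is an absolute constant $C$ such that $\alpha_m(n,p,K)\le C/K$ for all $n\ge4$, $1<p<\infty$ and $K>K_p$.
\end{thm}

All our upper bounds are produced by gradient fields $a=\nabla F$, and for $p=2$ the integrands can be taken in $C^\infty(\R^n)$. Hence minimizers of smooth uniformly convex functionals in dimension $n\ge4$ admit no uniform estimate with exponent $c(n)K^{-1/2}$. The same construction shows that the theorem of Lee and Oh leaves no room in the structure constants.

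\begin{cor}[Rigidity of $C^{p'}$ regularity]\label{cor1}
Let $p>2$. The class $\mathcal A(n,p,p-1)$ consists of the field $|\xi|^{p-2}\xi$ alone. If $K>p-1$ and $n$ is large and even, then $\mathcal A(n,p,K)$ contains the gradient of the $p$-th power of a smooth norm for which \eqref{eq} has a solution not in $C^{1,1/(p-1)}_{loc}(B_1)$.
\end{cor}

These results do not determine $\alpha_m$ completely. We do not know whether $\varepsilon_n$ can be chosen independently of $n$, whether Theorem \ref{thm2} holds for $n=3$, or whether $\alpha_m$ is bounded below by a power of $K$. The Appendix gives such a bound at the center of a rotationally symmetric solution. We also do not determine the optimal exponent of the $p$-Laplacian itself.

Let us describe the proofs. For (a) we follow the averaged Hessian of $u$ from one scale to the next. Following the quadratic part of a solution is also the starting point for the $p$-Laplacian near $p=2$ in \cite{LL,LO}. The new ingredient is to measure the Hessian by its \emph{determinant} instead of a norm. The first variation of the determinant contains $Da$ only through $j\langle Da\,\hat x,\hat x\rangle-\tr Da$ and a boundary term, where $j$ is the effective rank, and \eqref{struct} controls this expression pointwise. For the upper bounds we build subsolutions vanishing on the Simons cone. Such barriers go back to Bombieri, De Giorgi and Giusti \cite{BDG}, see also \cite{DP}, and Mooney \cite{M} used the same symmetry to construct a non-$C^1$ minimizer of a degenerate functional in $\R^4$.

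\subsection*{Notations}
We write $B_r$ for the ball of radius $r$ about the origin, $\hat x=x/|x|$, and $e(g)$ for the symmetric part of the Jacobian of a vector field $g$. The singular values of an $n\times n$ matrix are $\sigma_1\ge\dots\ge\sigma_n$, and $\sigma_{n+1}=0$.

\subsection*{Organization of the paper}
Section \ref{sec2} contains the decay estimate for small ratios, and Section \ref{sec3} the singular solutions. The theorems are proved in Section \ref{sec4}. Symmetric solutions are treated in the Appendix, Section \ref{sec5}.

\section{Sharp decay estimates for small ratios}\label{sec2}

In this section $K=1+k$ with $k>0$ small. Fix a radial, radially nonincreasing $\varphi\in C_c^\infty(B_{1/2})$ with integral one, and let $\varphi_r=r^{-n}\varphi(\cdot/r)$. For a solution $u$ put
\[
b_r=\int\varphi_r\nabla u,\qquad H_r=\int u\,D^2\varphi_r,\qquad
E_r=\frac1r\sup_{B_r}|\nabla u-b_r-H_rx|.
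\]
The averaged Hessian $H_r$ will be measured by
\begin{equation}\label{N}
\mathcal N(H)=\max_{1\le j\le n}c_j(\sigma_1\cdots\sigma_j)^{1/j},
\qquad1=c_1<c_2<\dots<c_n.
\end{equation}
This function is continuous and one-homogeneous, and $|H|\le\mathcal N(H)\le c_n|H|$.

\begin{prop}\label{step}
There are weights $c_j$ and numbers $\theta,\eta,\kappa,k_0\in(0,1)$, depending only on $n$, with the following property. If $k\le k_0$, $a\in\mathcal A(n,p,1+k)$, and $u$ solves \eqref{eq} with $\mathcal N(H_1)\le1$ and $E_1\le\eta$, then
\[
\mathcal N(H_\theta)\le\theta^{-(1-\kappa)k}\qquad\text{and}\qquad E_\theta\le\eta.
\]
\end{prop}

We first relate $p$ to $K$.

\begin{lem}\label{const}
If $a\in\mathcal A(n,p,K)$, then $K\ge K_p$; in particular $|p-2|\le K-1$. If $p>2$ and $K=p-1$, then $a(\xi)=|\xi|^{p-2}\xi$.
\end{lem}

\begin{proof}
Let $m(\rho)$ be the mean of $a\cdot\hat\xi$ over $\partial B_\rho$. Then $m'$ is the mean of $\langle Da\,\hat\xi,\hat\xi\rangle$, and $(n-1)m/\rho$ is the mean of the tangential divergence of $a$. Hence both $(p-1)m$ and $m$ lie between $\rho^{p-1}$ and $K\rho^{p-1}$, which gives $K\ge K_p$. If $K=p-1$, then $m=\rho^{p-1}$, so $\langle Da\,\hat\xi,\hat\xi\rangle=K|\xi|^{p-2}$ everywhere. By \eqref{struct}, $Da\,\hat\xi=K|\xi|^{p-2}\hat\xi$, and we integrate along rays.
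\end{proof}

Next we linearize the class at $k=0$. Call $g\in W^{1,2n}(B_3;\R^n)$ \emph{admissible} if
\begin{equation}\label{adm}
e(g)(z)=\big(\mu\log|b+z|+c\big)I+S(z),\qquad 0\le S\le I,
\end{equation}
for some $|\mu|\le1$, $b\in\R^n$ and $c\in\R$. We use Korn's inequality: on a ball, the $L^{2n}$ distance from $Dg$ to the constant skew matrices is at most $C(n)\|e(g)\|_{L^{2n}}$.

\begin{lem}\label{lin}
Let $k_i\to0$ and $a_i\in\mathcal A(n,p_i,1+k_i)$. Let $u_i$ be corresponding solutions with $|\nabla u_i-b^i|\le2$ in $B_1$, where $b^i\in\R^n$. Along a subsequence,
\begin{equation}\label{lineq}
\Delta u_i=-k_i\dv g_i(\nabla u_i-b^i)\quad\text{in }B_1,
\end{equation}
where $g_i$ converges uniformly in $B_3$ to an admissible field. Moreover, the gradients $\nabla u_i$ are equicontinuous in $B_{1/2}$.
\end{lem}

\begin{proof}
Set
\[
\tilde a_i(z)=\frac{a_i(b^i+z)-a_i(b^i)}{(1+|b^i|)^{p_i-2}},\qquad
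\omega_i(z)=\Big(\frac{|b^i+z|}{1+|b^i|}\Big)^{p_i-2}.
\]
Then $e(\tilde a_i)=\omega_i(I+k_iS_i)$ with $0\le S_i\le I$. By Lemma \ref{const} we may assume that $(p_i-2)/k_i\to\mu\in[-1,1]$, and that either $b^i\to b$ or $|b^i|\to\infty$. The functions $(\omega_i-1)/k_i$ converge in $L^{2n}(B_3)$, to $\mu\log(|b+z|/(1+|b|))$ in the first case and to zero in the second.

By Korn's inequality there are skew matrices $\Omega_i$ such that
\[
g_i(z)=k_i^{-1}\big(\tilde a_i(z)-z-\Omega_iz\big)
\]
is bounded in $W^{1,2n}(B_3)$. A subsequence converges weakly and uniformly, and the limit is admissible. Since $\dv(\Omega_i\nabla u_i)=0$, we obtain \eqref{lineq}.

If $|b^i|\le3$, equicontinuity follows from the interior $C^{1,\alpha}$ estimate, whose exponent and constant are uniform for bounded $K$ and for $p$ in compact subsets of $(1,\infty)$ \cite[Section 5]{Li}. If $|b^i|>3$, the derivatives of $u_i$ solve linear equations with bounded ellipticity ratio, and the De Giorgi--Nash estimate applies to $\nabla u_i-b^i$.
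\end{proof}

Let $\psi\in C_c^\infty(B_{1/2})$ be the radial function with $\nabla\psi=-x\varphi$, and let $\psi_r=r^{-n}\psi(\cdot/r)$. For $0<\theta<1/4$ define
\[
L=\log(1/\theta),\qquad\Psi=\int_\theta^1r\,\psi_r\,dr.
\]
Since $\partial_r\varphi_r=r\Delta\psi_r$, we have $\Delta\Psi=\varphi-\varphi_\theta$. Testing \eqref{lineq} with $D^2\Psi$ therefore gives
\begin{equation}\label{incr}
H_\theta(u_i)-H_1(u_i)=-k_i\sum_m\int D^2\partial_m\Psi\;g_i^m(\nabla u_i-b^i)\,dx.
\end{equation}
This leads us to the matrix
\[
\mathcal T_g(H)=-\sum_m\int D^2\partial_m\Psi(x)\,g^m(Hx)\,dx.
\]
The following lemma is the core of the argument.

\begin{lem}\label{core}
Let $2\le j\le n$ and $0<\varrho\le1$. Let $M$ be a symmetric matrix of rank $j$ whose nonzero eigenvalues have moduli in $[\varrho,1]$ and are not all of one sign. Let $M^+$ be its pseudoinverse. Then for every admissible $g$,
\[
\tr\big(M^+\mathcal T_g(M)\big)\le(j-\kappa')L+C',
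\]
where $\kappa'>0$ and $C'$ depend only on $n$ and $\varrho$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to the range of $M$.} After a rotation, the range is $\R^j\times\{0\}$. The functions $g^m(Mx)$ do not depend on $x_{j+1},\dots,x_n$, so the terms with $m>j$ in $\mathcal T_g(M)$ vanish. In the others we integrate these variables out. This replaces $\varphi,\psi,\Psi$ by their marginals on $\R^j$. The marginals have the same properties and satisfy the same relations, with $j$ in place of $n$, and we keep their names.

Likewise, we now write $g$ for the restriction of $(g^1,\dots,g^j)$ to $\R^j$. It satisfies \eqref{adm} in the sense of distributions on $\R^j$, with some new $S$. This follows by mollification, because $b\mapsto\log|b+\cdot|$ is continuous from $\R^n$ to $L^1_{loc}(\R^j)$.

Since $\nabla[g^m(Mx)]=M\nabla g^m(Mx)$, an integration by parts cancels $M^+$ against $M$:
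\[
\tr\big(M^+\mathcal T_g(M)\big)=\int_{\R^j}D^2\Psi(x):e(g)(Mx)\,dx=:J(M).
\]

\emph{Step 2: a formula for $J$.} This step also applies when $M$ is the identity $I$ of $\R^j$. From $D^2\psi=-\varphi I+|x||\nabla\varphi|\,\hat x\otimes\hat x$ we get
\[
D^2\Psi=\frac{\varphi-\varphi_\theta}{j}\,I+W\,(j\,\hat x\otimes\hat x-I),
\]
where
\[
W(x)=\frac1j\int_\theta^1|x||\nabla\varphi_r|\,\frac{dr}r
=\frac{|x|^{-j}}j\int_{|x|}^{|x|/\theta}t^j|\varphi'(t)|\,dt.
\]
Thus $W\ge0$ and $\int W=L$. Also, for some $c,r_0>0$ depending only on $n$,
\begin{equation}\label{W}
W(x)\ge c|x|^{-j}\qquad\text{if }\theta\le|x|\le r_0.
\end{equation}
For a unit vector $z$ let $\delta(S,z)=j-1-j\langle Sz,z\rangle+\tr S$. Since $0\le S\le I$ and $j\ge2$,
\begin{equation}\label{delta}
\delta(S,z)\ge1+\tr S-2\langle Sz,z\rangle\ge0.
\end{equation}
Put $D(M)=\int W(x)\,\delta(S(Mx),\hat x)\,dx$. Below, $O(1)$ denotes a quantity bounded in terms of $n$ and $\varrho$. Treating $|b|\le r$ and $|b|>r$ separately, we find
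\[
\int\varphi_r\log|b+Mx|\,dx=\log(|b|+r)+O(1).
\]
With $L'=\log\frac{|b|+1}{|b|+\theta}$ it follows that
\begin{equation}\label{trace}
\frac1j\int(\varphi-\varphi_\theta)\tr e(g)(Mx)\,dx=\mu L'+O(1).
\end{equation}
The scalar part of $e(g)$ is orthogonal to $j\,\hat x\otimes\hat x-I$. Hence
\begin{equation}\label{J}
J(M)=(j-1)L-D(M)+\mu L'+O(1).
\end{equation}

\emph{Step 3: comparison with the identity.} Two integrations by parts and \eqref{trace} give $J(I)=\int\Delta\Psi\,\dv g=j\mu L'+O(1)$. Comparing with \eqref{J} for the identity, we find $\mu L'=L-D(I)/(j-1)+O(1)$. Therefore
\begin{equation}\label{J2}
J(M)=jL-D(M)-\frac{D(I)}{j-1}+O(1).
\end{equation}

It remains to see that the two deficits cannot both be small. For unit vectors $z,z'$, the only eigenvalue of $I-z\otimes z-z'\otimes z'$ that can be negative is $-|z\cdot z'|$. So \eqref{delta} yields
\[
\delta(S,z)+\delta(S,z')\ge2+2\tr\big(S(I-z\otimes z-z'\otimes z')\big)\ge2-2|z\cdot z'|.
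\]
Substitute $Mx$ for $x$ in $D(I)$ and apply \eqref{W} at $x$ and at $Mx$. This gives
\[
D(M)+D(I)\ge c\varrho^j\int_{\theta/\varrho\le|x|\le r_0}\Big(1-\frac{|x\cdot Mx|}{|x||Mx|}\Big)\frac{dx}{|x|^j}.
\]
The matrices $M$ under consideration form a compact set containing no multiple of $I$. The spherical mean of the bracket is therefore bounded below by a positive constant. Thus $D(M)+D(I)\ge c(n,\varrho)L-O(1)$, and \eqref{J2} proves the lemma.
\end{proof}

The weights in \eqref{N} serve to remove the assumption on the small eigenvalues.

\begin{lem}\label{weights}
There are weights $c_j$ and numbers $\kappa,\theta_0>0$, depending only on $n$, such that the following holds for $\theta\le\theta_0$. Let $H$ be symmetric and traceless with $\mathcal N(H)=1$, and let $j$ attain the maximum in \eqref{N}. Then $\sigma_j>\sigma_{j+1}$. If $M$ is obtained from $H$ by keeping the $j$ eigenvalues of largest modulus and replacing the others by zero, then
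\[
\tr\big(M^+\mathcal T_g(H)\big)\le j(1-2\kappa)L
\]
for every admissible $g$.
\end{lem}

\begin{proof}
We first bound the truncation error. The $L^{2n}$ mean oscillation of $\log|b+z|$ on any ball is bounded by a dimensional constant. By the inequalities of Korn and Morrey, for each $r\le1$ there is a linear map $A_r$ with $[g-A_r]_{C^{0,1/2}(B_r)}\le Cr^{1/2}$. The kernel $D^3\psi_r$ annihilates linear functions and has $L^1$ norm $Cr^{-3}$, while $|Hx-Mx|\le\sigma_{j+1}r$ in $B_r$. Integrating against $r\,dr$ we obtain
\begin{equation}\label{trunc}
|\mathcal T_g(H)-\mathcal T_g(M)|\le C(n)\,\sigma_{j+1}^{1/2}L.
\end{equation}

Take $c_2=n$. Since $H$ is traceless, $\sigma_1\le(n-1)\sigma_2$, and so $j\ge2$. From $\sigma_1\le1$ and $\sigma_1\cdots\sigma_j=c_j^{-j}$ we get
\[
\sigma_j\ge\varrho_j:=c_j^{-j},\qquad\text{and}\qquad
\sigma_{j+1}\le c_j^{\,j}\,c_{j+1}^{-j-1}\quad\text{if }j<n.
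\]
Suppose $c_j$ has been chosen, and let $\kappa_j',C_j'$ be the constants of Lemma \ref{core} for $\varrho=\varrho_j$. If $j<n$, choose $c_{j+1}$ so large that the last inequality forces
\[
n\sigma_{j+1}<\varrho_j\qquad\text{and}\qquad
n\varrho_j^{-1}C(n)\sigma_{j+1}^{1/2}\le\kappa_j'/2.
\]
For $j=n$ these hold trivially. The first condition gives $\sigma_j>\sigma_{j+1}$. Together with $\tr H=0$, it also shows that $M$ has eigenvalues of both signs. Lemma \ref{core} and \eqref{trunc} now give
\[
\tr\big(M^+\mathcal T_g(H)\big)\le(j-\kappa_j'/2)L+C_j'.
\]
None of these choices involves $\theta$. We take $\kappa=\min_j\kappa_j'/(8n)$, and $\theta_0$ so small that $C_j'\le\kappa_j'L/4$ for all $j$.
\end{proof}

\subsection*{Proof of Proposition \ref{step}}
Fix $c_j$ and $\kappa$ as in Lemma \ref{weights}. If $v$ is harmonic and $|\nabla v-Hx|\le\eta$ in $B_{1/2}$ for a symmetric $H$, then $|D^3v|\le C\eta$ in $B_{1/4}$. Hence $E_\theta(v)\le C_0(n)\theta\eta$. Fix $\theta\le\theta_0$ with $C_0\theta\le1/2$.

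We claim that the bound for $\mathcal N(H_\theta)$ holds whenever both $\eta$ and $k$ are small. Otherwise there are solutions $u_i$ with $k_i\to0$, $E_1(u_i)\to0$ and $\mathcal N(H_1(u_i))\le1$, but
\begin{equation}\label{contra}
\log\mathcal N(H_\theta(u_i))>(1-\kappa)k_iL.
\end{equation}
We may assume $H_1(u_i)\to H$. With $b^i=b_1(u_i)$, we then have $\nabla u_i-b^i\to Hx$ uniformly in $B_1$. Apply Lemma \ref{lin}. By \eqref{lineq}, $H$ is traceless, and by \eqref{incr},
\[
H_\theta(u_i)=H_1(u_i)+k_i\mathcal T_g(H)+o(k_i).
\]
In particular $\mathcal N(H)=1$. Along a subsequence, the maximum defining $\mathcal N(H_\theta(u_i))$ is attained at a fixed index $j$, which is then maximizing for $H$ too. Since $\sigma_j>\sigma_{j+1}$ at $H$, the function $\log(\sigma_1\cdots\sigma_j)$ is smooth on symmetric matrices near $H$, with differential $X\mapsto\tr(M^+X)$ at $H$. Lemma \ref{weights} gives
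\[
\log\mathcal N(H_\theta(u_i))\le\log\mathcal N(H_1(u_i))+(1-2\kappa)k_iL+o(k_i),
\]
contradicting \eqref{contra}. This proves the claim, and we fix $\eta$ accordingly.

Suppose finally that $E_\theta(u_i)>\eta$ for solutions satisfying the hypotheses with $k_i\to0$. By Lemma \ref{lin}, a subsequence of $u_i-u_i(0)-b^i\cdot x$ converges in $C^1(\overline B_{1/2})$ to a harmonic function $v$ with $|\nabla v-Hx|\le\eta$. Then $\eta\le E_\theta(v)\le\eta/2$, which is impossible. \qed

\section{Singular solutions along the Simons cone}\label{sec3}

Let $n=2d$ and $x=(x',x'')\in\R^d\times\R^d$. Write $r=|x'|$, $s=|x''|$ and $\mathcal C=\{s<r\}$. We consider integrands $F(\xi)=\Phi(|\xi'|,|\xi''|)$ that are $p$-homogeneous and smooth off the origin, with $\Phi$ symmetric in its two arguments, and such that $\nabla F$ satisfies \eqref{struct} for some $\lambda,\Lambda$. The \emph{ratio} of $F$ is the least possible value of $\Lambda/\lambda$. We say that $F$ \emph{has exponent at most $\gamma$} if $\dv\nabla F(\nabla u)=0$ has a solution in $B_1$ that is not $C^{1,\alpha}$ near the origin for any $\alpha>\gamma$.

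\begin{prop}\label{high}
Let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] If $p\ge2$ and $K>p-1$, then for all large $d$ there is an $F$ with ratio less than $K$ and exponent at most $1/K+\varepsilon$.
\item[(ii)] For $p=2$ there is $d=d(\varepsilon)$ such that, for every $0<k\le1$, some $F$ has ratio less than $1+(1+\varepsilon)k$ and exponent at most $(1+\varepsilon k)/(1+k)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{four}
Let $p=2$ and $d=2$. For every small $\gamma>0$ there is an $F$ with ratio at most $C/\gamma$ and exponent at most $\gamma$. The constant $C$ is absolute.
\end{prop}

Both propositions only require a subsolution.

\begin{lem}\label{barrier}
Let $v=V(r,s)$ be homogeneous of degree $1+\gamma>1$ and smooth in $\overline{\mathcal C}\setminus\{0\}$. Suppose that $v>0$ in $\mathcal C$, $v=0$ on $\partial\mathcal C$, and $\dv\nabla F(\nabla v)\ge0$ in $\mathcal C$. Then $F$ has exponent at most $\gamma$.
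\end{lem}

\begin{proof}
Extend $v$ oddly under the exchange of $x'$ and $x''$. Let $u$ minimize $\int_{B_1}F(\nabla u)$ with boundary values $v$, so that $u\in C^1(B_1)$. By uniqueness, $u$ is invariant under $O(d)\times O(d)$ and odd under the exchange. Thus $\nabla u(0)=0$ and $u=0$ on $\partial\mathcal C$. The comparison principle in $\mathcal C\cap B_1$ gives $u\ge v$. In particular $u(x',0)\ge c|x'|^{1+\gamma}$ with $c>0$.
\end{proof}

Extend $\Phi$ evenly in each variable, and denote its derivatives by subscripts. For $v=V(r,s)$ we have
\begin{equation}\label{op}
\dv\nabla F(\nabla v)=
\underbrace{D^2\Phi(\nabla V):D^2V}_{X}
+(d-1)\underbrace{\Big(\frac{\Phi_1(\nabla V)}r+\frac{\Phi_2(\nabla V)}s\Big)}_{Y}.
\end{equation}

\subsection*{Proof of Proposition \ref{high}}
\emph{Step 1: the integrand.} Use polar coordinates $(\rho,\pi/4+t)$ in the first quadrant. Fix an even cutoff $0\le\phi\le1$, supported in $(-\pi/8,\pi/8)$ and equal to one near zero. For $k>0$ and small $\varsigma>0$ let
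\[
\Phi=\rho^p\Big(\frac1p+k\zeta(t)\Big),\qquad
\zeta(t)=\varsigma\big(\sqrt{t^2+\varsigma^2}-\varsigma\big)\phi(t).
\]
Then $\zeta(0)=\zeta'(0)=0$ and $\zeta''(0)=1$, while $|\zeta|+|\zeta'|\le C\varsigma$ and $-C\varsigma\le\zeta''\le1+C\varsigma$. The eigenvalues of $D^2F$ are those of $D^2\Phi$, together with $\Phi_1/|\xi'|$ and $\Phi_2/|\xi''|$. After division by $\rho^{p-2}$, each differs by at most $C(p)k\varsigma$ from one of $p-1$, $1+k\zeta''$ and $1$. In every dimension the ratio of $F$ is therefore at most
\begin{equation}\label{ratio}
\frac{\max\{p-1,1+k\}+Ck\varsigma}{1-Ck\varsigma}.
\end{equation}

Let $\Theta(z)=\Phi_2(1,z)/\Phi_1(1,z)$. Euler's identity gives $\Theta'=\det D^2\Phi/((p-1)\Phi_1^2)>0$. By symmetry, $\Theta$ is odd and $\Theta(1/z)=1/\Theta(z)$. Hence $\Theta$ is a diffeomorphism of $\R$, and $\Theta(1)=1$. Evaluating at $t=0$ gives $\Theta'(1)=1+k$.

\emph{Step 2: the barrier.} We prescribe the direction of its gradient. Let $\delta=\varsigma k$ and
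\[
T(\tau)=\tau\,\frac{1+(1+\delta)\tau^2}{1+\delta+\tau^2},\qquad
\chi=\Theta^{-1}\circ T,\qquad\gamma=\chi'(1).
\]
Since $1\le T'(1)\le1+\delta$,
\begin{equation}\label{gamma}
0<\gamma\le\frac{1+\varsigma k}{1+k}.
\end{equation}
The function $\chi$ is odd, $\chi(1/\tau)=1/\chi(\tau)$, and $1-\tau\chi$ vanishes only at $\tau=\pm1$, to first order. By the choice of $\gamma$, the formulas
\[
h'=\frac{\tau\chi'-\gamma\chi}{1-\tau\chi},\qquad h(0)=0,
\]
define a smooth even function on $\R$. With $\tau=s/r$ put
\[
V=r^{1+\gamma}\big(1-\tau\chi(\tau)\big)e^{h(\tau)}.
\]
Differentiation gives
\[
\nabla V=(1+\gamma)r^\gamma e^h\,(1,-\chi).
\]
The corresponding $v$ is smooth in $\overline{\mathcal C}\setminus\{0\}$, positive in $\mathcal C$ and zero on $\partial\mathcal C$.

The functions $V(r,s)$ and $-V(s,r)$ are homogeneous of the same degree, and their gradients are parallel. By Euler's identity their quotient is locally constant off the diagonal. Their gradients agree on the diagonal, so the functions coincide. Consequently the term $X$ in \eqref{op} is odd under the exchange of $r$ and $s$, and vanishes at $\tau=1$. For $r=1$ and $0<\tau\le1$ we thus have
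\begin{equation}\label{XY}
|X|\le C(1-\tau),\qquad
Y=\Phi_1\Big(1-\frac{T(\tau)}\tau\Big)=\Phi_1\frac{\delta(1-\tau^2)}{1+\delta+\tau^2}\ge c\,\delta(1-\tau).
\end{equation}
Neither $X$ nor $Y$ depends on $d$. For large $d$ the expression \eqref{op} is nonnegative in $\mathcal C$, and Lemma \ref{barrier} applies.

\emph{Step 3: the parameters.} For (i), take $1+k$ slightly below $K$ and then $\varsigma$ small, and use \eqref{ratio} and \eqref{gamma}.

For (ii), fix $\varsigma$ small in terms of $\varepsilon$. All the functions above depend smoothly on $k\in[0,1]$. At $k=0$ we have $\Phi=\rho^2/2$ and $V=r^2-s^2$, so $X=0$. Hence \eqref{XY} improves to $|X|\le Ck(1-\tau)$ and $Y\ge ck(1-\tau)$, with constants depending only on $\varsigma$. One value of $d$ therefore serves for all $k\in(0,1]$. \qed

\subsection*{Proof of Proposition \ref{four}}
\emph{Step 1: the integrand and the barrier.} Let $\Gamma$ be the convolution of $|y|$ with an even mollifier that is supported in $[-1/3,1/3]$ and nonincreasing on $[0,\infty)$. Then $\Gamma$ is smooth, even and convex, and $\Gamma(y)=|y|$ for $|y|\ge1/3$. Also $0\le\Gamma-y\Gamma'\le1/3$, and $\Gamma'$ is concave on $[0,\infty)$. For $\xi_1,\xi_2\ge0$ define
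\[
N(\xi_1,\xi_2)=\frac{\xi_1+\xi_2}2\big(1+\gamma\Gamma(z/\gamma)\big),\qquad z=\frac{\xi_1-\xi_2}{\xi_1+\xi_2}.
\]
This function is convex, being the perspective of a convex function. It equals $\max\{\xi_1,\xi_2\}$ for $|z|\ge\gamma/3$. Its partial derivatives are
\begin{equation}\label{dN}
\tfrac12\big[1\pm\Gamma'(y)+\gamma(\Gamma(y)-y\Gamma'(y))\big]\ge0,\qquad y=z/\gamma.
\end{equation}
So $F_0=\frac12N(|\xi'|,|\xi''|)^2$ is convex and smooth off the origin, and $D^2F_0\le (C/\gamma)I$. We shall take $F=F_0+\frac\eta2|\xi|^2$ with an absolute $\eta>0$. Its ratio is at most $C/\gamma$.

For a small absolute $\tau_0>0$ set
\[
\tilde s=\tau_0r\,\Gamma\Big(\frac s{\tau_0r}\Big),\qquad
V=(r-\tilde s)(r+\tilde s)^\gamma.
\]
Then $v$ is smooth in $\overline{\mathcal C}\setminus\{0\}$, positive in $\mathcal C$ and zero on $\partial\mathcal C$. Let $t=r+s$ and $y=(r-s)/t$. We claim that, for small $\gamma$,
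\begin{equation}\label{claim}
\dv\nabla F_0(\nabla v)\ge y/4\qquad\text{on }\mathcal C\cap\{t=1\}.
\end{equation}

\emph{Step 2: the region $s\ge\tau_0r/3$.} Here $\tilde s=s$, so $V_r=t^\gamma(1+\gamma y)$, $-V_s=t^\gamma(1-\gamma y)$ and $z=\gamma y$. By \eqref{dN}, the two radial components of $\nabla F_0(\nabla v)$ are
\[
\pm\tfrac12t^\gamma(1+\gamma\Gamma)\big[1\pm\Gamma'+\gamma(\Gamma-y\Gamma')\big].
\]
These expressions are smooth up to $\gamma=0$. At $t=1$ the divergence of this field in $\R^4$ is a smooth function of $\gamma$ and $y\in(-1,1)$, odd in $y$. For $\gamma=0$ it equals
\[
-y\Gamma''+\frac{2(\Gamma'-y)}{1-y^2}.
\]
If $0\le y\le1/3$, concavity gives $y\Gamma''\le\Gamma'$ and $\Gamma'\ge3y$, so this is at least $\Gamma'-2y\ge y$. If $y\ge1/3$, it equals $2/(1+y)\ge y$. In the present region $y$ stays away from $1$. The divergence is therefore at least $y-C\gamma y$, which proves \eqref{claim} here.

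\emph{Step 3: the region $s\le\tau_0r/3$.} Here $\tilde s\le\tau_0r/3$, so $\tilde y=(r-\tilde s)/(r+\tilde s)\ge1/3$. The function $\tilde s(r,s)$ is convex and one-homogeneous, with nonnegative partial derivatives. Hence $\tilde s_r+\tilde s_s\le\tilde s(1,1)=1$. Up to the factor $(r+\tilde s)^\gamma$,
\[
V_r=1+\gamma\tilde y-(1-\gamma\tilde y)\tilde s_r\ge(1+\gamma\tilde y)\tilde s_s,
\qquad -V_s=(1-\gamma\tilde y)\tilde s_s.
\]
Thus $z\ge\gamma\tilde y\ge\gamma/3$, and $\dv\nabla F_0(\nabla v)=V_{rr}+V_r/r$. At $\gamma=0$ the last expression is
\[
\frac{1-\tilde s_r-r\tilde s_{rr}}r\ge\frac{1-C\tau_0}r.
\]
We fix $\tau_0$ with $C\tau_0\le1/2$. Then \eqref{claim} follows for small $\gamma$ by continuity.

Finally, $\Delta v$ is smooth on $\overline{\mathcal C}\cap\{t=1\}$, uniformly in $\gamma$, and vanishes on $\partial\mathcal C$ by symmetry. So $|\Delta v|\le C_1y$ there, with $C_1$ absolute. With $\eta=1/(4C_1)$, Lemma \ref{barrier} applies. \qed

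\section{Proof of the main theorems}\label{sec4}

The next lemma carries examples with $p=2$ to every $p$ and every higher dimension.

\begin{lem}\label{transfer}
Let $K>K_p$. Let $G$ be a two-homogeneous integrand on $\R^{2d}$ as in Section \ref{sec3}, with ratio less than $K$ and exponent at most $\gamma$. Then $\alpha_m(n,p,K)\le\gamma$ for all $n\ge2d$.
\end{lem}

\begin{proof}
Multiply $G$ by a constant and add a quadratic form in the remaining variables. We obtain a two-homogeneous $G\in C^{1,1}(\R^n)$ whose Hessian has eigenvalues in a compact subset of $(1,K)$. Let $w$ be the corresponding singular solution. Since $K>K_p$, there is $F_0=c|\xi|^p$ such that the eigenvalues of $|\xi|^{2-p}D^2F_0$ also lie in $(1,K)$.

For small $\varepsilon$, take a logarithmic cutoff $\phi\in C_c^\infty(B_\varepsilon)$ with $0\le\phi\le1$, equal to one near zero, and with $|z||\nabla\phi|+|z|^2|D^2\phi|\le\varepsilon$. Fix a unit vector $\xi_0$. Let $G_\delta$ be a mollification of $G$, and set
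\begin{align*}
R_\delta(z)&=G_\delta(z)+F_0(\xi_0)+\nabla F_0(\xi_0)\cdot z-F_0(\xi_0+z),\\
F^\delta(\xi_0+z)&=F_0(\xi_0+z)+\phi(z)R_\delta(z).
\end{align*}
For small $\delta$ we have $|R_\delta|+|z||\nabla R_\delta|\le C|z|^2$ on the support of $\nabla\phi$, with $C$ independent of $\varepsilon$. Hence $D^2F^\delta$ is within $C\varepsilon$ of a convex combination of $D^2F_0$ and $D^2G_\delta$. We can therefore fix $\varepsilon$ so that $\nabla F^\delta\in\mathcal A(n,p,K)$ for all small $\delta$. If $p=2$, then $F^\delta$ is smooth on all of $\R^n$.

Multiply $w$ by a small positive constant, so that $\nabla w(\overline B_{1/2})$ lies in the interior of $\{\phi=1\}$. Let $w_\delta$ minimize $\int_{B_1}G_\delta(\nabla\,\cdot)$ with boundary values $w$. Then $w_\delta\to w$ in $W^{1,2}(B_1)$, and in $C^1(\overline B_{1/2})$ by the De Giorgi--Nash estimate. For small $\delta$, the function $\xi_0\cdot x+w_\delta$ thus solves \eqref{eq} in $B_{1/2}$ with $a=\nabla F^\delta$. If \eqref{est} held for some $\alpha>\gamma$, we could let $\delta\to0$ and conclude that $w\in C^{1,\alpha}(B_{1/4})$, a contradiction.
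\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(a) Let $K=1+k$ with $k\le\varepsilon_n:=\min\{k_0,\kappa\}$, and put $\beta=(1-\kappa)k$. The class $\mathcal A(n,p,K)$ is invariant under $a\mapsto c^{1-p}a(c\,\cdot)$ for $c>0$. So translates, dilates and positive multiples of solutions solve equations in the same class.

Let $u$ be a solution with $|\nabla u|\le1$, and let $x_0\in B_{1/2}$. A fixed small multiple of $u(x_0+x/2)$, which we call $v$, satisfies $\mathcal N(H_1)\le1$ and $E_1\le\eta$. By Proposition \ref{step}, so does $\theta^{\beta-2}v(\theta x)$. By induction,
\[
|H_{\theta^i}(v)|+E_{\theta^i}(v)\le2\theta^{-i\beta}\qquad\text{for all }i\ge0.
\]
Hence $|\nabla v(x)-\nabla v(0)|\le C|x|^{1-\beta}$ in $B_1$. Since $x_0$ is arbitrary, \eqref{est} holds with $\alpha=1-\beta$. As $(1-\kappa)(1+k)<1$,
\begin{equation}\label{lower}
\alpha_m(n,p,1+k)\ge1-(1-\kappa)k>\frac1{1+k}.
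\end{equation}

(b) Combine Proposition \ref{high}(i) for $p=2$ with Lemma \ref{transfer}.

(c) By \eqref{lower}, the upper limit as $K\downarrow1$ is less than one for each $n$. By Proposition \ref{high}(ii) and Lemma \ref{transfer},
\[
1-\alpha_m\big(n,2,1+(1+\varepsilon)k\big)\ge\frac{(1-\varepsilon)k}{1+k}
\qquad\text{for }n\ge2d(\varepsilon),\ 0<k\le1.
\]
For these $n$ the lower limit is at least $(1-\varepsilon)/(1+\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For large $K$, apply Proposition \ref{four} with $\gamma=2C/K$, and then Lemma \ref{transfer}. For bounded $K$ it suffices to enlarge the constant, because $\alpha_m\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The first assertion is contained in Lemma \ref{const}. The second follows from Proposition \ref{high}(i) with $1/K+\varepsilon<1/(p-1)$, since the integrand there is even, convex and $p$-homogeneous.
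\end{proof}

\section{Appendix: Decay estimates for rotationally symmetric solutions}\label{sec5}

The solutions of Section \ref{sec3} are invariant under $SO(d)\times SO(d)$. We show that, for $p=2$, no example with such a symmetry can improve the order $1/K$ of Proposition \ref{four} at its center.

\begin{prop}
Let $a=\nabla F\in\mathcal A(n,2,K)$, and let $u$ solve \eqref{eq} with $|\nabla u|\le1$. Suppose that $u$ is invariant under a compact connected group $\mathcal G\subset SO(n)$ with no nonzero fixed vector. Then
\[
|\nabla u(x)|\le C|x|^{c/K}\qquad\text{in }B_{1/2},
\]
where $c>0$ depends only on $n$ and $\mathcal G$, and $C$ also depends on $K$.
\end{prop}

\begin{proof}
Write $\nabla u=w\nu$ with $w=|\nabla u|$. For $Z$ in the Lie algebra of $\mathcal G$, invariance gives $D\nu(x)Zx=Z\nu$ almost everywhere in $\{w>0\}$. No unit vector is annihilated by every such $Z$. Hence $|D\nu|^2\ge c_0|x|^{-2}$ there, for some $c_0=c_0(\mathcal G)\in(0,1]$.

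The derivatives $\partial_mu\in W^{1,2}_{loc}$ solve $\dv(A\nabla\partial_mu)=0$, where $A$ is symmetric and $I\le A\le KI$. Test with $\phi^2w^{q-2}\partial_mu$, where $q>2$, and sum over $m$:
\[
\int\phi^2\Big((q-1)w^{q-2}A\nabla w\cdot\nabla w+w^q\sum_mA\nabla\nu_m\cdot\nabla\nu_m\Big)
=-2\int\phi\,w^{q-1}A\nabla w\cdot\nabla\phi.
\]
Young's inequality gives
\[
c_0\int\frac{\phi^2w^q}{|x|^2}\le\frac K{q-1}\int w^q|\nabla\phi|^2.
\]
Take $q=1+2Kn^2/c_0$. Let $\phi$ be $\max\{|x|,\varepsilon\}^{-n}$ times a cutoff supported in $B_1$ and equal to one in $B_{3/4}$. The part of the right-hand side over $B_{3/4}$ can be absorbed. Letting $\varepsilon\to0$, we obtain $\int_{B_{3/4}}w^q|x|^{-2n-2}\le C$. The local boundedness estimate for $\partial_mu$ in the ball of radius $|x|/2$ about $x$ now yields $w(x)^q\le C|x|^{n+2}$. Since $(n+2)/q\ge c_0/(3nK)$, the proof is complete.
\end{proof}

\end{document}
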